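# Global validity of the Cross–Newell equation for large modulations via a dynamic blow-up parameter

Claude

*Autonomous unpublished manuscript*

**Abstract.** A periodic pattern whose wave vector varies slowly, but by an amount of order one, is formally governed by a quasilinear phase equation. For stationary stripes this is the Cross–Newell equation. We justify this description on unbounded time intervals, for semilinear parabolic systems in any dimension. Following the blow-up approach to dynamic bifurcations, we replace the small parameter of the modulation ansatz by a variable which evolves in time. For stationary stripes, let $\varepsilon$ bound the initial error and the initial gradient of the wave vector. Then the error is $O(\varepsilon|\log\varepsilon|)$ in the supremum norm for as long as the phase equation keeps the wave vector in a given compact part of the Busse balloon. The same bound holds for travelling waves whose phase has small curvature decaying like $1/t$. We obtain three consequences: (i) slowly modulated stripes with wave vectors in a compact convex part of the balloon never form defects, (ii) any two stripe patterns joined by a segment of stable wave vectors mix in a self-similar way, and (iii) rarefaction waves of arbitrary strength between stable wave trains are nonlinearly stable.

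## 1 Introduction

Periodic patterns in convection, chemical reactions and optics occur in continuous families parametrised by their wave vector [3]. For a parabolic system

$$\partial_tu=A(\nabla)u+f(u),\qquad x\in\mathbb R^d,\quad u\in\mathbb R^N, \tag{1.1}$$

such a family has the form $U(k\cdot x-\omega(k)t,k)$. The set $\mathcal B$ of wave vectors for which the pattern is spectrally stable is called the *Busse balloon*. On a large domain a pattern seldom has a single wave vector, and one describes it by the ansatz

$$u(x,t)\approx U\big(\Phi(x,t),\nabla\Phi(x,t)\big). \tag{1.2}$$

Here $\nabla\Phi$ varies slowly, but may range over a large part of $\mathcal B$. Formal expansions going back to [4, 9, 20] lead to the *phase equation*

$$\partial_t\Phi+\omega(\nabla\Phi)=D(\nabla\Phi):\nabla^2\Phi . \tag{1.3}$$

For stationary stripes $\omega\equiv0$, and (1.3) is known as the *Cross–Newell* or phase diffusion equation.

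Rigorous justifications of (1.3) are mostly of two kinds. The first allows large variations of the wave vector, but only for bounded intervals of the slow time. This includes the work of Melbourne and Schneider [15] on the real Ginzburg–Landau equation, and that of Métivier and Zumbrun [17] on reaction-diffusion systems on the hyperbolic time scale. See also [5].

The second kind is global in time, but keeps the wave vector close to one fixed value. Diffusive stability under localised perturbations [23] has been extended to phase offsets [10, 12, 21], to bounded perturbations [6], and to two-dimensional patterns with phase sources [16]. Alexopoulos and de Rijk [1] treat large bounded phase modulations with small gradient in one dimension. They point out that their hypotheses exclude different wavenumbers at the two ends of the line.

We consider the problem of removing both restrictions at once. The model case is *diffusive mixing*, in which stripes with two different wavenumbers are placed side by side. It was solved for the one-dimensional real Ginzburg–Landau equation by Bricmont and Kupiainen [2] for small wavenumbers, and by Gallay and Mielke [8] throughout the stable band. These are the closest earlier results. Both use the gauge symmetry of that equation, which gives exact equations for amplitude and phase. We know of no global result with order-one variations of the wave vector for a system without this symmetry, such as the Swift–Hohenberg equation.

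Our starting point is an idea of Jelbart, Hummel and Kuehn [11]. In their study of slow passage through a Turing bifurcation, the small parameter of the Ginzburg–Landau ansatz becomes the radial variable $r(t)$ of a blow-up, and the error is measured relative to $r(t)$. In our problem no parameter drifts. Instead, the length scale of the modulation grows under its own dynamics, and we take $r(t)$ to be its inverse. The residual then becomes integrable in time.

To exploit this we correct the phase at regular intervals. The result is a pseudo-orbit of (1.3), similar to those used by Schneider [22] for the Ginzburg–Landau approximation. The main point is that the corrections are summable, and that the additional residual they create is smaller than the error they remove. This gives an error bound which does not depend on the length of the time interval.

The paper is organised as follows. Section 2 contains the hypotheses and recalls the classical scaling. The main results are stated in Section 3. We derive the phase equation in Section 4 and study it in local charts in Section 5. Section 6 proves the error estimate and its consequences, and Section 7 concludes. Standard parabolic estimates are collected in Appendix A.

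## 2 The classical phase approximation

We write $\|\cdot\|$ for the supremum norm on $\mathbb R^d$. We set $\mathbb T=\mathbb R/2\pi\mathbb Z$ and write $\langle\cdot,\cdot\rangle$ for the inner product of $L^2(\mathbb T,d\theta/2\pi)$. Solutions of (1.1) are bounded mild solutions. Solutions of (1.3) are continuous, have bounded gradient, and are smooth after the initial time. The following is assumed throughout.

**(H1)** The function $f$ is smooth. The symbol $A$ is a polynomial of degree $2m\ge2$ with real matrix coefficients, whose principal part satisfies $\operatorname{Re}\,\bar v^{T}A_{2m}(i\xi)v\le-a|\xi|^{2m}|v|^2$ for some $a>0$. There are an open set $\mathcal B\subset\mathbb R^d\setminus\{0\}$ and smooth functions $U:\mathbb T\times\mathcal B\to\mathbb R^N$ and $\omega:\mathcal B\to\mathbb R$ such that, for every $k\in\mathcal B$, we have $U':=\partial_\theta U\not\equiv0$ and

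$$A(k\partial_\theta)U+\omega(k)U'+f(U)=0. \tag{2.1}$$

For $\zeta\in\mathbb C^d$ we define the Bloch operators on $L^2(\mathbb T)$ and the Brillouin zone by

$$L_k(\zeta)=A(k\partial_\theta+\zeta)+\omega(k)\partial_\theta+f'(U),\qquad \Sigma_k=\{\xi\in\mathbb R^d:|\xi\cdot k|\le|k|^2/2\}.$$

**(H2)** For each $k\in\mathcal B$, zero is an algebraically simple eigenvalue of $L_k(0)$ and all other eigenvalues have negative real part. For some $a_k>0$ and all $\xi\in\Sigma_k$, the spectrum of $L_k(i\xi)$ lies in $\{\operatorname{Re}\lambda\le-a_k|\xi|^2\}$.

This is the usual diffusive spectral stability. We write $U_{\rm ad}(\cdot,k)$ for the adjoint null function with $\langle U_{\rm ad},U'\rangle=1$, and $c(k)=\nabla\omega(k)$ for the group velocity.

We call the family *symmetric* if $\omega\equiv0$, $A(-\zeta)=A(\zeta)$, and there is a matrix $S$ with

$$S^2=I,\qquad SA=AS,\qquad f(Su)=Sf(u),\qquad U(-\theta,k)=SU(\theta,k).$$

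Even Turing patterns have $S=I$. For the real Ginzburg–Landau equation, $S$ is complex conjugation. The small rolls of the Swift–Hohenberg equation $\partial_tu=-(1+\Delta)^2u+vu-u^3$ form a symmetric family. They satisfy (H2) inside the Eckhaus band if $d=1$, and between the zigzag and Eckhaus boundaries if $d=2$ [18, 23].

In the classical treatment of a symmetric family one sets $\Phi=\varepsilon^{-1}\bar\Phi(\varepsilon x,\varepsilon^2t)$ with $\varepsilon$ fixed. After adding correction terms to (1.2), the residual is $O(\varepsilon^3)$. A bound of this form cannot be integrated over all times, and the linearisation has no spectral gap with which to damp it.

## 3 Main results

### 3.1 Dynamic ansatz and modulation equation

We replace $\varepsilon$ by the variable

$$r(t)=(\varepsilon^{-2}+t)^{-1/2}. \tag{3.1}$$

For a symmetric family, the transformation $\Phi=r^{-1}\bar\Phi(\bar x,\bar t)$ with $\bar x=rx$ and $\partial_t=r^2\partial_{\bar t}$ turns (1.3) into

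$$\partial_{\bar t}\bar\Phi=D(\bar\nabla\bar\Phi):\bar\nabla^2\bar\Phi+\tfrac12\bar x\cdot\bar\nabla\bar\Phi-\tfrac12\bar\Phi,\qquad \partial_{\bar t}r=-\tfrac12r .$$

For $t\ll\varepsilon^{-2}$ this is the classical scaling. For $t\gg\varepsilon^{-2}$ it is the self-similar scaling of [2, 8]. Since $r$ decays exponentially in $\bar t$, a phase error of size $O(r)$ per unit of $\bar t$ has a small sum.

Let $A_i$ and $A_{ij}$ denote partial derivatives of the polynomial $A$. The matrix $D$ is defined by $D_{ij}=\langle U_{\rm ad},F_{ij}\rangle$, where $F_{ij}$ is the symmetrisation in $i,j$ of

$$\big(A_i(k\partial_\theta)+c_i(k)\big)\partial_{k_j}U+\tfrac12A_{ij}(k\partial_\theta)U'. \tag{3.2}$$

We set $J=2m+3$.

**Proposition 3.1** (Improved ansatz). *The matrix $D(k)$ is positive definite, and the critical eigenvalue of $L_k(\zeta)$ satisfies*

$$\lambda_k(\zeta)=-c(k)\cdot\zeta+\zeta^TD(k)\zeta+O(|\zeta|^3). \tag{3.3}$$

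*There is an ansatz $V[\phi]$ which is a smooth function of $(\phi,\nabla\phi,\nabla^2\phi,\nabla^3\phi)$, is periodic in $\phi$, and equals $U(\phi,\nabla\phi)$ where $\nabla^2\phi$ and $\nabla^3\phi$ vanish. It has the following property. Let $\phi$ solve (1.3), with $\nabla\phi$ in a compact subset of $\mathcal B$ and $q_j:=|\nabla^j\phi|\le1$ for $2\le j\le J$. Then*

$$\operatorname{Res}[\phi]:=A(\nabla)V[\phi]+f(V[\phi])-\partial_tV[\phi]$$

*satisfies*

$$|\operatorname{Res}[\phi]|\le C\Big(q_2^2+\sum_{j=3}^Jq_j\Big). \tag{3.4}$$

*If the family is symmetric, then*

$$|\operatorname{Res}[\phi]|\le C\Big(q_2^3+q_2q_3+q_3^2+\sum_{j=4}^Jq_j\Big). \tag{3.5}$$

### 3.2 Error estimates and dynamics

#### 3.2.1 Approximation dynamics

Fix a compact set $\mathcal K\subset\mathcal B$ and a number $M\ge1$. Neither is assumed small. Let $0<T\le\infty$. A solution $\Phi$ of (1.3) on $[0,T)$, with initial value $\Phi_0$, is called *admissible* if $\nabla\Phi$ takes values in $\mathcal K$ and one of the following holds:

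* **(S)** The family is symmetric and $\|\nabla^2\Phi_0\|\le\varepsilon$.
* **(T)** $\|\nabla^2\Phi(t)\|\le Mr(t)^2$ for $0\le t<T$.

Case (T) is intended for travelling waves. We put $\kappa=1$ in case (S) and $\kappa=2$ in case (T).

**Lemma 3.2** (Derivative bounds). *An admissible solution satisfies*

$$\|\nabla^j\Phi(t)\|\le C_j\,r(t)^\kappa\,t^{1-j/2},\qquad j\ge2,$$

*for $0<t<T$ in case (S) and for $1\le t<T$ in case (T). The constants do not depend on $\varepsilon$, $T$ or $\Phi$.*

To describe mixing, let $k_-\ne k_+$ be wave vectors whose connecting segment lies in $\mathcal B$. Let $e$ be a unit vector parallel to $k_+-k_-$, with either orientation, and put $z=e\cdot x$. Limits as $z\to\pm\infty$ are understood uniformly in the other variables. For $\theta_*\in\mathbb R$ define the continuous wedge

$$\Phi^w_0(x)=\theta_*+k_\pm\cdot x\qquad\text{for }\pm z\ge0 .$$

Any two asymptotic phase constants can be made equal by a translation in $x$, so a single constant $\theta_*$ suffices.

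**Lemma 3.3** (Approximation dynamics).

*(i) Let the family be symmetric, and let $\nabla\Phi_0$ take values in a compact convex subset of $\mathcal B$. Then $\Phi$ is global and $\nabla\Phi$ remains in that subset.*

*(ii) Let the family be symmetric. The solution with initial value $\Phi_0^w$ has the form*

$$\Phi^w(x,t)=\theta_*+k_-\cdot x+\sqrt t\,\Psi(z/\sqrt t).$$

*Let $\phi$ be a solution on $t\ge s>0$ with gradient in a compact subset of $\mathcal B$. If $\phi(s)-\Phi^w(s)\to0$ as $|z|\to\infty$, then $\|\phi(t)-\Phi^w(t)\|\to0$ as $t\to\infty$.*

*(iii) Let $d=1$, and let $\mathcal K\subset\mathcal B$ be the interval with endpoints $k_\pm$. Assume that $\omega''\ne0$ on $\mathcal K$ and $c(k_-)<c(k_+)$. Let $\Phi_0'$ be monotone and smooth with bounded derivatives, with limits $k_\pm$ at $\pm\infty$ and $\|\Phi_0''\|\le\varepsilon^2$. Then $\Phi$ is admissible of type (T) with $T=\infty$ and $M=M(\mathcal K)$, and*

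$$\|\partial_x\Phi(\cdot,t)-k_{\rm fan}(\cdot/t)\|\to0 .$$

*Here $k_{\rm fan}$ is the inverse of $c|_{\mathcal K}$ on $[c(k_-),c(k_+)]$, extended by the constants $k_\pm$.*

#### 3.2.2 Error estimates

The following is our main result.

**Theorem 3.4** (Validity of the phase approximation). *There are $\varepsilon_0,C>0$, depending only on the system, $\mathcal K$ and $M$, with the following property. Let $0<\varepsilon<\varepsilon_0$ and $0<T\le\infty$. Let $\Phi$ be admissible on $[0,T)$, and let $u_0\in L^\infty$ satisfy*

$$\|u_0-U(\Phi_0,\nabla\Phi_0)\|\le\varepsilon . \tag{3.6}$$

*Then the solution of (1.1) with initial value $u_0$ exists on $[0,T)$, and*

$$\sup_{0\le t<T}\|u(t)-U(\Phi(t),\nabla\Phi(t))\|\le C\varepsilon|\log\varepsilon| . \tag{3.7}$$

*More precisely, for each $t\in[0,T)$ there is a function $\psi(\cdot,t)$ such that*

$$\|u-U(\Phi+\psi,\nabla\Phi)\|+\|\nabla\psi\|\le Cr(t),\qquad \|\psi\|\le C\varepsilon|\log\varepsilon| . \tag{3.8}$$

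In case (S), the only assumption on $\Phi$ at positive times is that its wave vector stays in $\mathcal K$. Thus the Cross–Newell equation is valid for as long as it predicts a uniformly stable pattern. No localisation is required, and the phase need not stay within a bounded distance of an affine function.

#### 3.2.3 Pattern dynamics

Combining the error estimate with the approximation dynamics gives the following description of solutions of (1.1).

**Theorem 3.5** (Pattern dynamics). *Let $\mathcal K\subset\mathcal B$ be compact and convex. Assume (3.6), with $\varepsilon$ sufficiently small depending on the system and $\mathcal K$.*

*(i) (Absence of defects.) Let the family be symmetric, $\nabla\Phi_0\in\mathcal K$ and $\|\nabla^2\Phi_0\|\le\varepsilon$. Then $u$ is global, $\nabla\Phi$ stays in $\mathcal K$, and (3.7)–(3.8) hold for all $t\ge0$.*

*(ii) (Diffusive mixing.) Suppose in addition that $k_\pm\in\mathcal K$, and that $\Phi_0-\Phi^w_0$ and $u_0-U(\Phi_0,\nabla\Phi_0)$ tend to zero as $|z|\to\infty$. Then*

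$$\|u(t)-U(\Phi^w(t),\nabla\Phi^w(t))\|\to0\qquad\text{as }t\to\infty .$$

*(iii) (Rarefaction waves.) Under the assumptions of Lemma 3.3(iii), $u$ is global, (3.7)–(3.8) hold for all $t\ge0$, and*

$$\sup_x\big|u(x,t)-U\big(\Phi(x,t)+\psi(x,t),k_{\rm fan}(x/t)\big)\big|\to0 .$$

**Remark 3.6.** Phases satisfying the assumptions of (ii) are obtained by mollifying $\Phi^w_0$ with an even kernel on a scale $C/\varepsilon$. For $d=1$, assertion (ii) extends the self-similar convergence found in [8] to all symmetric families, and in particular to any two wavenumbers in the Eckhaus band of the Swift–Hohenberg equation. For $d\ge2$ it also covers stripes which meet at a finite angle.

## 4 Derivation of the modulation equation

In this section we prove Proposition 3.1. We give a derivative of $\phi$ of order $j\ge2$ the *weight* $j-1$. This is its order in $r$ under the transformation of Section 3.1. We seek

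$$V[\phi]=U+U_1+U_2,$$

where $U_j$ is a polynomial of weight $j$ in these derivatives. Its coefficients are smooth in $(\theta,k)$ and are evaluated at $(\phi,\nabla\phi)$.

On such expressions $\partial_{x_i}$ acts as $k_i\partial_\theta+\partial_i$. Here $\partial_i$ differentiates $k$ and its derivatives, and raises the weight by one. We eliminate time derivatives using (1.3). Then $\operatorname{Res}[\phi]$ becomes a smooth function of $(\phi,\nabla\phi,\dots,\nabla^J\phi)$, whose Taylor expansion in $\nabla^2\phi,\dots,\nabla^J\phi$ we order by weight.

**Weights zero and one.** The term of weight zero vanishes by (2.1). The term of weight one is

$$L_k(0)U_1+\sum_{i,j}\big(F_{ij}-D_{ij}U'\big)\partial_i\partial_j\phi .$$

By the definition of $D$, there is a unique $U_1$ with $\langle U_{\rm ad},U_1\rangle=0$ for which this vanishes. Taylor's theorem now gives (3.4), for any choice of $U_2$. If the family is not symmetric we take $U_2=0$.

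**Weight two for symmetric families.** Call a function even or odd according to its parity under $v(\theta)\mapsto Sv(-\theta)$. This map commutes with $L_k(0)$. The functions $U$ and $\partial_kU$ are even, while $U'$ and $F_{ij}$ are odd. Hence $U_1$ is odd.

The term of weight two is $L_k(0)U_2+F_2$, where $F_2$ consists of the following contributions:

* terms of $A(\nabla)U$ with two factors $\partial_i$, and hence an even number of factors $\partial_\theta$;
* terms of $A(\nabla)U_1$ with one factor $\partial_i$, and hence an odd number of factors $\partial_\theta$;
* the term $\frac12f''(U)(U_1,U_1)$;
* the terms $-(D:\nabla^2\phi)\,\partial_\theta U_1$ and $-\partial_kU\cdot\nabla(D:\nabla^2\phi)$.

All of these are even. The spectral projection onto the kernel of $L_k(0)$ preserves parity and has odd range, so it annihilates $F_2$. We can therefore solve $L_k(0)U_2=-F_2$, and Taylor's theorem gives (3.5).

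**The critical eigenvalue.** Linearise the differential expression $\operatorname{Res}[\phi]$ at $\phi=k\cdot x$ in the direction $e^{\zeta\cdot x}$. The linearisation of $V$ is $e^{\zeta\cdot x}P(k\cdot x)$, with $P=U'+O(|\zeta|)$. That of $\operatorname{Res}$ is

$$e^{\zeta\cdot x}\big(L_k(\zeta)+c\cdot\zeta-\zeta^TD\zeta\big)P .$$

There are no terms of weight zero or one, so the factor multiplying $e^{\zeta\cdot x}$ is $O(|\zeta|^3)$. Pairing with the adjoint eigenfunction of $\lambda_k(\zeta)$ yields (3.3). Positivity of $D$ then follows from (H2). ∎

## 5 Dynamics in charts and proofs of Lemmas 3.2–3.3

Fix a compact neighbourhood $\mathcal K'\subset\mathcal B$ of $\mathcal K$. We keep $D$ and $\omega$ unchanged near $\mathcal K'$ and extend them smoothly to $\mathbb R^d$, so that $D$ is uniformly positive definite and both are constant outside a compact set. For symmetric families we keep $\omega\equiv0$. By Lemma A.2, the extended equation (1.3) is globally solvable.

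Constants $C$ may depend on the system, $\mathcal K'$ and $M$. Dependence on the step length $\tau$ introduced below is always indicated by a subscript.

### 5.1 Local charts

For a solution $\phi$ and a point $(x_0,t_0)$, put $k=\nabla\phi(x_0,t_0)$. The *tangent plane wave* and the co-moving coordinate are

$$\ell=\phi(x_0,t_0)+k\cdot(x-x_0)-\omega(k)(t-t_0),\qquad y=x-x_0-c(k)(t-t_0).$$

**Lemma 5.1.** *Suppose $|\nabla^2\phi|\le\eta$ on a time interval of length at most $R^2$ containing $t_0$, where $\eta R^2\le M_1$. Then on this interval*

$$|\nabla\phi-k|\le C\eta(R+|y|),\qquad|\phi-\ell|\le C\eta(R+|y|)^2,$$

*with $C$ depending on $M_1$.*

*Proof.* Let $\chi_R$ be a standard mollifier supported in $|y|\le R$, and put $\bar k(t)=\int\chi_R(y)\nabla\phi\,dx$. Then $|\nabla\phi-\bar k|\le\eta(R+|y|)$. Differentiating (1.3) and integrating the diffusion term by parts gives

$$|\bar k'|\le C\eta\big(|\bar k-k|+\eta R\big)+C\eta/R .$$

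Since $|\bar k(t_0)-k|\le\eta R$, Grönwall's inequality gives $|\bar k-k|\le C\eta R$. This proves the first bound.

Along $y=0$, the time derivative of $\phi-\ell$ is $O(|\nabla\phi-k|^2+\eta)=O(\eta)$. Integrating in time and then in space proves the second bound. ∎

Given a plane wave $\ell$ and a radius $R$, we define a chart by

$$\phi=\ell+R^{2-\kappa}\,p(\bar x,\bar t),\qquad\bar x=y/R,\qquad\bar t=(t-t_0)/R^2 . \tag{5.1}$$

Equation (1.3) becomes

$$\partial_{\bar t}p=D(k+R^{1-\kappa}\bar\nabla p):\bar\nabla^2p-\Omega(\bar\nabla p). \tag{5.2}$$

In case (S) we have $\Omega=0$. In case (T),

$$\Omega(q)=R^2\big[\omega(k+q/R)-\omega(k)-c(k)\cdot q/R\big].$$

The coefficients and all their derivatives are bounded on bounded sets. These bounds are uniform in $R>0$ in case (S), and in $R\ge1$ in case (T). Hence Lemma A.1 applies to (5.2) with constants independent of $R$. Note that $p=0$ is a solution.

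### 5.2 Proof of Lemma 3.2

Fix $(x_0,t_0)$ and take $R=\sqrt{t_0}$. We work on $|\bar x|\le1$, $-\frac12\le\bar t\le0$.

In case (S), let $\ell$ be the affine function tangent to $\Phi_0$ at $x_0$. Comparison with paraboloids gives $|\Phi-\ell|\le\varepsilon(|x-x_0|^2+Ct)$. Thus $|p|\le C\varepsilon R$, while $|\bar\nabla p|\le\operatorname{diam}\mathcal K$. Lemma A.1, applied to $p$ and $0$, gives $|\bar\nabla^jp(0,0)|\le C_j\min(1,\varepsilon R)$. Therefore

$$|\nabla^j\Phi(x_0,t_0)|\le C_j\min(R^{-1},\varepsilon)R^{2-j}\le C_j\,r(t_0)R^{2-j}.$$

In case (T), let $\ell$ be tangent to $\Phi$ at $(x_0,t_0)$. Lemma 5.1 with $\eta=2Mr(t_0)^2$ gives

$$|p|+|\bar\nabla p|\le Cr(t_0)^2R^2\le C.$$

Lemma A.1 then gives $|\nabla^j\Phi(x_0,t_0)|\le C_jr(t_0)^2R^{2-j}$. ∎

### 5.3 Pseudo-orbits

Let $\Phi$ be admissible, let $\tau\ge1$, and put $t_n=n\tau$. Let $g_2,g_3,\dots$ be a finite or infinite sequence of smooth functions, each bounded together with all its derivatives.

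Set $\phi^1=\Phi$. For $n\ge2$, let $\phi^n$ be the solution of (1.3) on $t\ge t_n$ with

$$\phi^n(t_n)=\phi^{n-1}(t_n)+g_n .$$

We write

$$\psi_n=\phi^n-\phi^{n-1},\qquad\beta_n=\max_{0\le j\le J+3}\tau^{j/2}\|\nabla^jg_n\| .$$

The next lemma says that each correction spreads diffusively, however many corrections precede it.

**Lemma 5.2.** *There is $C_*\ge1$, independent of $\tau$, $\varepsilon$, $T$ and $n$, such that if $\sum_l\beta_l\le1/(2C_*)$, then*

$$\|\nabla^j\psi_n(t)\|\le C_*\beta_n(\tau+t-t_n)^{-j/2},\qquad t_n\le t<T . \tag{5.3}$$

*This holds for $0\le j\le J$, and for $0\le j\le J+4$ when $t\ge t_n+\tau$.*

*Proof.* Lemma A.2 gives $\|\psi_n(t)\|\le\beta_n$. For the derivatives we use induction on $n$. Put $R(t)=(\tau+t-t_n)^{1/2}$, so that $1\le R(t)^2\le t$. Let $t_0$ be a time such that

$$\|\nabla\psi_n(t)\|\le1/R(t)\qquad\text{for }t_n\le t\le t_0 . \tag{5.4}$$

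This holds for $t_0$ close to $t_n$, since $\beta_n\le\frac12$.

Fix $x_0$. We use the chart (5.1) with $R=R(t_0)$ and with $\ell$ tangent to $\Phi$ at $(x_0,t_0)$, on the cylinder

$$|y|\le R,\qquad\max(t_n,t_0-R^2/2)\le t\le t_0 .$$

There we have $|\nabla\Phi-k|\le CR^{1-\kappa}$. This is trivial in case (S) and follows from Lemma 5.1 in case (T). By (5.4) and the induction hypothesis, $\nabla\phi^{n-1}$ and $\nabla\phi^n$ are within $3/R$ of $\nabla\Phi$. The chart representatives of $\phi^{n-1}$ and $\phi^n$ therefore have gradients bounded by a constant which does not depend on $C_*$.

If $t_0\ge t_n+\tau$, the cylinder has full height. Lemma A.1(i) gives

$$|\nabla^j\psi_n(x_0,t_0)|\le C\beta_nR^{-j},\qquad j\le J+4.$$

If $t_0<t_n+\tau$, then $\tau\le R^2<2\tau$ and the cylinder starts at $t_n$. At that time

$$\phi^{n-1}=\Phi+\sum_{2\le l<n}\psi_l,\qquad\phi^n=\phi^{n-1}+g_n,$$

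and $t_n\ge t_l+\tau$ for each $l<n$. Lemma 3.2, the induction hypothesis and $C_*\sum\beta_l\le\frac12$ bound the derivatives of orders $1,\dots,J+3$ of both representatives at time $t_n$. These bounds are again independent of $C_*$. Lemma A.1(ii) gives $|\nabla^j\psi_n(x_0,t_0)|\le C\beta_nR^{-j}$ for $j\le J$.

Choose $C_*\ge1$ larger than the constants in these two estimates. Then (5.3) holds at $t_0$, and it improves (5.4) by a factor $\frac12$. By continuity, (5.4) and (5.3) hold for all $t_0<T$. ∎

### 5.4 Proof of Lemma 3.3

In each part we choose $\mathcal K$ large enough to contain the compact sets in the statement. Assertion (i) follows from Lemma A.2.

**Assertion (ii).** The form of $\Phi^w$ follows from uniqueness, together with invariance under parabolic scaling and under translations orthogonal to $e$. In particular $\|\nabla^2\Phi^w(t)\|\le Ct^{-1/2}$.

The difference $\chi=\phi-\Phi^w$ is bounded and solves

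$$\partial_t\chi=D(\nabla\phi):\nabla^2\chi+b\cdot\nabla\chi,\qquad|b|\le b_0t^{-1/2}. \tag{5.5}$$

Let $0<a_0\le e^TDe\le a_1$. Put $\nu=(b_0+1)/a_0$ and $\mu=1/(4a_1)$, and define

$$G(\xi)=\sinh(\nu\xi)e^{-\mu\xi^2},\qquad Y(\xi)=\int_{|\xi|}^\infty G(\xi')\,d\xi' .$$

The function $Y$ is smooth and positive. For $\xi\ge0$ and $a\in[a_0,a_1]$ we have

$$aG'+(\xi/2-b_0)G\ \ge\ \cosh(\nu\xi)e^{-\mu\xi^2}\ \ge\ \alpha Y,$$

provided $\alpha>0$ is small. Hence $t^{-\alpha}Y(z/\sqrt t)$ is a supersolution of (5.5).

For each $\eta>0$ there is $C_\eta$ with $|\chi|\le\eta+C_\eta t^{-\alpha}Y(z/\sqrt t)$ at $t=s$. The maximum principle preserves this inequality, so $\limsup_{t\to\infty}\|\chi(t)\|\le\eta$.

**Assertion (iii).** By Lemma A.2, $k=\partial_x\Phi$ stays in $\mathcal K$. Following Oleinik's argument, set $q=\operatorname{sgn}(\omega'')D(k)\partial_xk$. Then

$$\partial_tq+c(k)\partial_xq+\frac{|\omega''(k)|}{D(k)}q^2=\partial_x\big(D(k)\partial_xq\big),\qquad0\le q(\cdot,0)\le C\varepsilon^2 .$$

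Comparison with functions of $t$ alone gives $0\le q\le C(\varepsilon^{-2}+t)^{-1}$. This proves (T), and shows that $k$ remains monotone.

The functions $k^\Lambda(x,t)=k(\Lambda x,\Lambda t)$ satisfy $|\partial_xk^\Lambda|\le M/t$ and

$$\partial_tk^\Lambda+\partial_x\omega(k^\Lambda)=\Lambda^{-1}\partial_x\big(D(k^\Lambda)\partial_xk^\Lambda\big).$$

They are therefore locally equicontinuous on $t>0$. Every limit as $\Lambda\to\infty$ is a bounded weak solution of the inviscid Riemann problem with $|\partial_xk|\le M/t$. By Oleinik's uniqueness theorem [19], it equals $k_{\rm fan}(x/t)$. Monotonicity makes the convergence at $t=1$ uniform in $x$. ∎

## 6 Proofs of Theorems 3.4 and 3.5

We modify $f$ to have compact support, leaving it unchanged within distance one of $U(\mathbb T\times\mathcal K')$. Solutions of (1.1) are then global. Estimate (3.7) will show that the modification has no effect.

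Put $\|v\|_{x_0}=\sup_xe^{-|x-x_0|}|v(x)|$. The kernel $E_t$ of $e^{tA(\nabla)}$ satisfies $\int|E_t(x)|e^{|x|}dx\le Ce^{Ct}$; see [7]. Suppose that $\partial_tw=A(\nabla)w+B(x,t)w+h$ with $|B|\le\sup|f'|$. Grönwall's inequality gives

$$\|w(t)\|_{x_0}\le C_\tau\Big(\|w(s)\|_{x_0}+\sup_{s\le t'\le t}\|h(t')\|_{x_0}\Big),\qquad s\le t\le s+\tau . \tag{6.1}$$

Taking the supremum over $x_0$ gives the same bound without weights. It applies to differences of solutions of (1.1), and to $w=u-V[\phi]$ with $h=\operatorname{Res}[\phi]$.

### 6.1 Evolution family estimates

Let $\ell=k\cdot x-\omega(k)t+\theta_0$ with $k\in\mathcal K'$. Let $\mathcal S(t,s)$ be the evolution family of the linearisation of (1.1) about $U(\ell,k)$. Denote by $\Gamma_k(\cdot,t)$ the Gaussian density with mean $c(k)t$ and covariance $2tD(k)$.

For reaction-diffusion systems on the line, estimates of the following type are known from [6, 13].

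**Lemma 6.1.** *There are $C,\tau_0\ge1$ such that $\|\mathcal S(t,s)w\|\le C\|w\|$ for all $t\ge s$. For $t-s\ge\tau_0$,*

$$\Big\|\mathcal S(t,s)w-U'(\ell(t),k)\;\Gamma_k(\cdot,t-s)*\big(U_{\rm ad}(\ell(s),k)\cdot w\big)\Big\|\le\frac{C\|w\|}{\sqrt{t-s}} .$$

*Proof.* We may take $s=0$. Conjugating with $e^{\sigma\cdot x}$, $\sigma\in\mathbb R^d$, and applying the Bloch transform shows that the kernel of $\mathcal S(t,0)$ is

$$\mathcal G(x,x',t)=\frac1{(2\pi)^d}\int_{\Sigma_k}e^{\zeta\cdot(x-x')}K_t\big(\ell(x,t),\ell(x',0);\zeta\big)\,d\xi,\qquad\zeta=\sigma+i\xi .$$

Here $K_t$ is the kernel of $e^{tL_k(\zeta)}$ with respect to $d\theta'/2\pi$. There are $\sigma_0,\xi_0,\vartheta>0$ such that, for $|\sigma|\le\sigma_0$ and $t\ge3$,

$$K_t=\mathbf 1_{|\xi|\le\xi_0}\,e^{t\lambda_k(\zeta)}\Pi(\theta,\theta';\zeta)+O\big(e^{-\vartheta t(1+|\xi|^2)}\big). \tag{6.2}$$

The function $\Pi=U'(\theta)U_{\rm ad}(\theta')^T+O(|\zeta|)$ is the kernel of the critical spectral projection.

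To see (6.2), first consider the corresponding estimate in the $L^2$ operator norm. For bounded $\xi$ it follows from (H2), sectoriality and compactness of the parameter set. For large $\xi$ it follows from the energy estimate, using (H1) and the inequality $|jk+\xi|\ge|\xi|$ for $j\in\mathbb Z$ and $\xi\in\Sigma_k$. The operator $e^{L_k(\zeta)}$ and its adjoint are uniformly bounded from $L^2$ to $L^\infty$. Applying these bounds in the first and last unit of time gives the pointwise estimate.

Now put $y=x-x'-c(k)t$. Choose $\sigma$ with $|\sigma|=t^{-1/2}$ and $\sigma\cdot y=-|y|/\sqrt t$. If $\xi_0$ is small and $t$ is large, then (3.3) gives, for $|\xi|\le\xi_0$,

$$\big|e^{t(\lambda_k(\zeta)+c\cdot\zeta)}\Pi(\zeta)-e^{t\zeta^TD\zeta}\Pi(0)\big|\le C\big(|\zeta|+t|\zeta|^3\big)e^{-t|\xi|^2/C}.$$

Moreover,

$$\Gamma_k(x-x',t)=(2\pi)^{-d}\int_{\mathbb R^d}e^{\zeta\cdot y+t\zeta^TD\zeta}\,d\xi.$$

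The remainder in (6.2) and the part $|\xi|>\xi_0$ of this integral contribute at most $Ce^{-t/C}e^{-|y|/\sqrt t}$. Therefore

$$|\mathcal G-\Pi(0)\Gamma_k|\le Ct^{-(d+1)/2}e^{-|y|/\sqrt t},\qquad t\ge\tau_0 .$$

Integration in $x'$ proves both assertions for $t\ge\tau_0$. For $t\le\tau_0$, boundedness follows from (6.1). ∎

### 6.2 Estimates for one nonlinear step

After a long but fixed time, most of the error has become a smooth phase shift. It can then be absorbed into the ansatz.

**Lemma 6.2.** *There is a constant $C_1$, and for each $\tau\ge\tau_0$ a number $\eta_\tau>0$, with the following property. Let $\phi$ solve (1.3) on $[s,s+\tau]$ with $\nabla\phi\in\mathcal K'$. Suppose that $\|\nabla^j\phi\|\le\eta_\tau$ for $2\le j\le J$ on this interval, and for $2\le j\le J+4$ at time $s+\tau$. Let $u$ solve (1.1), with*

$$\|u(s)-V[\phi(s)]\|\le\gamma\le\eta_\tau,\qquad\sup_{[s,s+\tau]}\|\operatorname{Res}[\phi]\|\le\rho\le\eta_\tau .$$

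*Then there is a smooth function $g$, bounded with all its derivatives, such that*

$$\|\nabla^jg\|\le C_1\gamma\tau^{-j/2}\qquad(0\le j\le J+3), \tag{6.3}$$

$$\|u(s+\tau)-V[\phi(s+\tau)+g]\|\le C_1\big(\tau^{-1/2}\gamma+\tau\rho\big). \tag{6.4}$$

*Proof.* Put $w=u-V[\phi]$. By (6.1),

$$\|w(t)\|\le C_\tau(\gamma+\rho),\qquad s\le t\le s+\tau. \tag{6.5}$$

With $k(x)=\nabla\phi(x,s+\tau)$, define

$$g(x)=\int\Gamma_{k(x)}(x-x',\tau)\;U_{\rm ad}\big(\phi(x',s),\nabla\phi(x',s)\big)\cdot w(x',s)\,dx' . \tag{6.6}$$

Differentiate $j$ times. The term in which all derivatives fall on $x-x'$ is bounded by $C\gamma\tau^{-j/2}$. Every other term contains a derivative of $k(x)$ and is bounded by $C_\tau\eta_\tau\gamma$. This gives (6.3) if $\eta_\tau$ is small. Derivatives of all higher orders are bounded by Lemma A.2.

Fix $x_0$, and let $\ell$ be the plane wave tangent to $\phi$ at $(x_0,s+\tau)$, with wave vector $k=k(x_0)$. Lemma 5.1 with $R=\sqrt\tau$ gives

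$$|\phi-\ell|+|\nabla\phi-k|+|V[\phi]-U(\ell,k)|\le C_\tau\eta_\tau\big(1+|x-x_0|^2\big). \tag{6.7}$$

By (6.5) and (6.7), the error satisfies

$$\partial_tw=A(\nabla)w+f'(U(\ell,k))w+\operatorname{Res}[\phi]+h,\qquad\|h\|_{x_0}\le C_\tau\eta_\tau(\gamma+\rho).$$

We evaluate the variation of constants formula at $(x_0,s+\tau)$ and consider its three terms.

* The residual contributes at most $C\tau\rho$, by the uniform bound in Lemma 6.1.
* The term $h$ contributes at most $C_\tau\eta_\tau(\gamma+\rho)$, by (6.1).
* The initial value contributes $U'(\phi,k)g(x_0)+O(\tau^{-1/2}\gamma)+O(C_\tau\eta_\tau\gamma)$. Here we use Lemma 6.1, and then (6.7) to replace $U_{\rm ad}(\ell,k)$ by $U_{\rm ad}(\phi,\nabla\phi)$.

Since $x_0$ is arbitrary, for small $\eta_\tau$ we obtain at time $s+\tau$

$$\|w-U'(\phi,\nabla\phi)g\|\le C(\tau^{-1/2}\gamma+\tau\rho).$$

Finally, Taylor's theorem and (6.3) give

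$$\|V[\phi+g]-V[\phi]-U'(\phi,\nabla\phi)g\|\le C\Big(\|g\|^2+\eta_\tau\|g\|+\sum_{j=1}^3\|\nabla^jg\|\Big)\le C\tau^{-1/2}\gamma .$$

These two bounds prove (6.4). ∎

### 6.3 Residual estimates

We measure the error at time $t_n=n\tau$ against the weight

$$\gamma_n=K\,r(t_n)/n,$$

where $K\ge1$ will be chosen later. From (3.1), for $\varepsilon\le\frac12$,

$$\gamma_l\le(n/l)^{3/2}\gamma_n\quad(l\le n),\qquad\sum_{l\ge1}\gamma_l\le CK\varepsilon|\log\varepsilon| . \tag{6.8}$$

In particular $\gamma_n\le3\gamma_{n+1}$.

**Lemma 6.3.** *Let $\phi^1,\dots,\phi^n$ be a pseudo-orbit with $\beta_l\le3C_1\gamma_l$ for $2\le l\le n$. Let $\varepsilon$ be sufficiently small depending on $\tau$ and $K$. Then for $t\in[t_n,t_{n+1}]$ with $t<T$, we have $\nabla\phi^n\in\mathcal K'$ and*

$$\|\phi^n-\Phi\|\le CK\varepsilon|\log\varepsilon|,\qquad\|\nabla^j(\phi^n-\Phi)\|\le CKr(t)\quad(1\le j\le J). \tag{6.9}$$

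*At $t=t_{n+1}$ the second bound holds for $j\le J+4$. Furthermore,*

$$\tau\|\operatorname{Res}[\phi^n]\|\le C_2\big(K^{-1}+\tau^{-1/2}\big)\gamma_n, \tag{6.10}$$

*where $C_2$ does not depend on $\tau$, $K$, $\varepsilon$ or $n$.*

*Proof.* By (6.8), Lemma 5.2 applies when $\varepsilon$ is small. It gives

$$\|\nabla^j(\phi^n-\Phi)\|\le s_j:=3C_1C_*\,\tau^{-j/2}\sum_{l=1}^n\gamma_l\,(n-l+1)^{-j/2}.$$

The numbers $s_j$ are nonincreasing in $j$, and $s_0\le CK\varepsilon|\log\varepsilon|\le1$. Splitting the sums at $l=n/2$ shows that

$$\sum_{l=1}^nl^{-3/2}(n-l+1)^{-j/2}\le Cn^{-j/2}\qquad(j=1,3).$$

Together with (6.8) and the Cauchy–Schwarz inequality, this yields

$$s_1\le Cn\gamma_n\le CKr(t),\qquad s_3\le C\tau^{-3/2}\gamma_n,\qquad s_2^2\le s_1s_3\le s_3 . \tag{6.11}$$

This proves (6.9), and hence $\nabla\phi^n\in\mathcal K'$ for small $\varepsilon$.

By Lemma 3.2,

$$\|\nabla^j\phi^n\|\le Cr^\kappa t^{1-j/2}+s_j,\qquad 2\le j\le J.$$

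We insert this in Proposition 3.1, using $r\le t^{-1/2}\le1$. In case (T), estimate (3.4) gives

$$\|\operatorname{Res}[\phi^n]\|\le C\big(r^4+r^2t^{-1/2}+s_2^2+s_3\big)\le C(r/t+s_3).$$

In case (S), estimate (3.5) gives

$$\|\operatorname{Res}[\phi^n]\|\le C\big(r^3+r^2t^{-1/2}+r/t+rt^{-1/2}s_2+s_2^2+s_3\big)\le C(r/t+s_3),$$

where we used $2rt^{-1/2}s_2\le r^2/t+s_2^2$. Since $\tau r(t)/t\le\gamma_n/K$, the bound (6.10) follows from (6.11). ∎

### 6.4 Proof of Theorem 3.4

**Step I: The initial interval.** On $[0,\tau]\cap[0,T)$ we have $\|\nabla^2\Phi\|\le C\varepsilon$. Fix $x_0$ and let $\ell$ be tangent to $\Phi$ at $(x_0,0)$. By (3.6), $\|u_0-U(\ell,k)\|_{x_0}\le C\varepsilon$.

By (6.1) and Lemma 5.1, both $u(x_0,t)$ and $U(\Phi,\nabla\Phi)(x_0,t)$ are within $C_\tau\varepsilon$ of $U(\ell(x_0,t),k)$. Hence

$$\|u(t)-U(\Phi(t),\nabla\Phi(t))\|\le C_\tau\varepsilon,\qquad t\le\tau .$$

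This proves (3.8) on the initial interval, with $\psi=0$. If $T>\tau$, Lemma 3.2 also gives

$$\|u(\tau)-V[\Phi(\tau)]\|\le C_\tau'\varepsilon.$$

**Step II: Choice of constants.** First fix $\tau\ge\tau_0$ so that $C_1(1+C_2)\tau^{-1/2}\le\frac16$. Then fix

$$K\ge\max(1,\ 6C_1C_2,\ 2C_\tau').$$

Finally take $\varepsilon_0$ so small that $\tau\le\varepsilon_0^{-2}$, that Lemma 6.3 applies, and that the bounds of Lemmas 3.2 and 6.3 imply the smallness conditions of Lemma 6.2. None of these choices depends on $n$ or $T$.

**Step III: Induction.** We construct a pseudo-orbit with $\beta_n\le3C_1\gamma_n$ for $n\ge2$, and

$$\|u(t_n)-V[\phi^n(t_n)]\|\le\gamma_n\qquad\text{whenever }t_n<T . \tag{6.12}$$

For $n=1$ this follows from Step I, since $r(\tau)\ge\varepsilon/2$.

Suppose it holds up to $n$, and that $t_{n+1}<T$. Apply Lemma 6.2 to $\phi^n$ on $[t_n,t_{n+1}]$, and let $g_{n+1}$ be the resulting correction. By (6.3),

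$$\beta_{n+1}\le C_1\gamma_n\le3C_1\gamma_{n+1}.$$

By (6.4) and (6.10),

$$\|u(t_{n+1})-V[\phi^{n+1}(t_{n+1})]\|\le C_1\big((1+C_2)\tau^{-1/2}+C_2K^{-1}\big)\gamma_n\le\tfrac13\gamma_n\le\gamma_{n+1}.$$

This closes the induction.

**Step IV: Conclusion.** For $t\in[t_n,t_{n+1})$ with $t<T$, put $\psi=\phi^n-\Phi$. The bounds on $\psi$ and $\nabla\psi$ in (3.8) are contained in (6.9). By (6.1), (6.10) and (6.12),

$$\|u(t)-V[\phi^n(t)]\|\le C_\tau\gamma_n\le C_\tau Kr(t).$$

By Lemma 3.2 and (6.9),

$$\|V[\phi^n]-U(\phi^n,\nabla\Phi)\|\le C\big(\|\nabla\psi\|+\|\nabla^2\phi^n\|+\|\nabla^3\phi^n\|\big)\le CKr(t).$$

Since $\tau$ and $K$ are now fixed, this proves (3.8), and (3.7) follows. In particular, $u$ never reaches the region where $f$ was modified. ∎

### 6.5 Proof of Theorem 3.5

Assertions (i) and (iii) follow from Theorem 3.4 and Lemma 3.3.

For (ii), put $\ell_\pm=\theta_*+k_\pm\cdot x$. By interpolation, $\nabla\Phi_0\to k_\pm$ as $z\to\pm\infty$. Hence $u_0-U(\ell_\pm,k_\pm)\to0$ as $z\to\pm\infty$. By (6.1), the same holds for $u(t)$ at each fixed $t$.

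If $\phi$ solves (1.3), then $\chi=\phi-\ell_\pm$ solves $\partial_t\chi=D(\nabla\phi):\nabla^2\chi$. Comparison with $\eta+C_\eta e^{\mp z+Ct}$ shows that the property

$$\phi-\ell_\pm\to0\qquad\text{as }z\to\pm\infty \tag{6.13}$$

is preserved in time. At positive times it extends to derivatives by interpolation. In particular, it holds for $\Phi^w$ and for $\phi^1=\Phi$.

If (6.13) holds for $\phi^n$, then $u(t_n)-V[\phi^n(t_n)]\to0$ as $|z|\to\infty$. By (6.6), the same is true of $g_{n+1}$. Thus (6.13) holds for every $\phi^n$.

By Lemma 5.2, $\nabla\phi^n\in\mathcal K'$ for all $t\ge t_n$. Lemma 3.3(ii) therefore gives $\|\phi^n(t)-\Phi^w(t)\|\to0$ for each fixed $n$. Since $\|\psi_l\|\le\beta_l$,

$$\limsup_{t\to\infty}\|\Phi(t)+\psi(t)-\Phi^w(t)\|\le\sum_{l>n}\beta_l .$$

The right-hand side tends to zero as $n\to\infty$.

Finally, $\Phi-\Phi^w$ is bounded and its Hessian tends to zero uniformly, so $\|\nabla\Phi-\nabla\Phi^w\|\to0$. The assertion now follows from (3.8). ∎

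## 7 Summary

We have shown that the phase equation describes slowly modulated patterns on unbounded time intervals, even when the wave vector varies by an amount of order one. Theorem 3.4 bounds the error in the supremum norm, so it determines the position of each stripe as well as the local wave vector. Theorem 3.5 transfers the invariant regions, self-similar solutions and rarefaction waves of the phase equation to the full system.

Treating the modulation parameter as a dynamic variable, as in [11], makes the residual summable. The proof then closes because of two gains. Over a time $\tau$, the part of the error which is not a phase shift contracts by a factor $O(\tau^{-1/2})$. The phase shifts enter the residual linearly only through derivatives of order at least three, so their accumulated effect carries the same small factor.

Several questions are left open. We do not claim that the logarithm in (3.7) is necessary. The constants are not uniform as $\mathcal K$ approaches the boundary of the Busse balloon, and condition (T) excludes persistent shocks. For hexagons, and for systems with conservation laws or mean flows, the modulation equations form a system, so the maximum principle used in Section 5 would need a replacement.

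## A Technical estimates

We use two consequences of the classical theory of scalar parabolic equations.

**Lemma A.1** (Local regularity). *Let $Q=B_1\times[-s_0,0]$ with $0\le s_0\le\frac12$. Let $p_1,p_2$ be smooth solutions on $Q$ of*

$$\partial_tp=a(\nabla p):\nabla^2p-\Omega(\nabla p),$$

*with $|\nabla p_i|\le L$. Assume that $a$ and $\Omega$ are smooth and that $a$ is uniformly positive definite. Fix $j_*\ge2$.*

*(i) If $s_0=\frac12$, then for $1\le j\le j_*$,*

$$|\nabla^jp_i(0,0)|\le C,\qquad|\nabla^j(p_1-p_2)(0,0)|\le C\sup_Q|p_1-p_2| .$$

*(ii) If $s_0<\frac12$ and $\|\nabla p_i(\cdot,-s_0)\|_{C^{j_*+2}(B_1)}\le L$, then the same bounds hold, with $C\|(p_1-p_2)(\cdot,-s_0)\|_{C^{j_*+1}(B_1)}$ added to the right-hand side of the second.*

*The constant depends only on $d$, $j_*$, $L$, the ellipticity constant, and bounds for finitely many derivatives of $a$ and $\Omega$ on $\{|q|\le L\}$.*

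*Proof.* The Hölder estimate for the gradient [14, Ch. VI, §1] bounds $\nabla p_i$ in a parabolic Hölder norm on smaller cylinders. In case (ii) it holds up to the initial time. Repeated use of the local Schauder estimates [14, Ch. IV, §10] then bounds the derivatives of $p_i$ of orders $1,\dots,j_*+2$.

The difference $v=p_1-p_2$ solves $\partial_tv=a(\nabla p_1):\nabla^2v+b\cdot\nabla v$, where $b$ is a smooth function of $\nabla p_1$, $\nabla p_2$ and $\nabla^2p_2$. The Schauder estimates for this linear equation give the second bound. ∎

**Lemma A.2** (Cauchy problem). *Let $D$ and $\omega$ be extended as in Section 5. For Lipschitz initial data, (1.3) has a unique global solution with the following properties.*

* *Its derivatives of positive order are bounded on compact time intervals after the initial time. They are bounded up to the initial time if the data are smooth with bounded derivatives of positive order.*
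* *Its gradient remains in the closed convex hull of the initial gradients.*
* *The supremum distance between two solutions is nonincreasing.*

*Proof.* For smooth data, local existence follows from Schauder theory. Directional derivatives of a solution, and differences of two solutions, satisfy linear parabolic equations with bounded coefficients and no term of order zero. The maximum principle gives the last two properties. The gradient bound and Lemma A.1 then give the first property and global existence.

Lipschitz data are treated by mollification. Comparison with paraboloids gives $\|\phi(t)-\phi(0)\|\le C\sqrt t$ for $t\le1$. Hence the distance estimate, and with it uniqueness, extends to the initial time. ∎
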